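\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ms}{\mathbf{M}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}

\title{The complexity of least-area homological Seifert surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a simple closed polygon in $\R^3$. Minimizing area among the homological Seifert surfaces of $K$ yields an oriented surface that is smooth and embedded away from $K$. We construct unknotted polygons with $n$ edges for which every such minimizer has genus at least $2^{cn}$. We also prove that computing the least area to a prescribed number of binary digits is PSPACE-hard. Both results follow from a simulation theorem: the least-area surfaces of suitable polygons evaluate planar circuits whose values are subsets of the real line.
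\end{abstract}

\section{Introduction}

\subsection{The results}

A Seifert surface of a knot $K\subset\R^3$ is an embedded oriented surface with boundary $K$. If one asks only for an integral $2$-chain with boundary $K$, one obtains a homological Seifert surface. Alonso Rodr\'iguez, Bertolazzi, Ghiloni and Specogna \cite{ABGS} compute such chains efficiently in a tetrahedral mesh, and propose them as a first step towards genuine Seifert surfaces.

The classical way to make a chain regular is to minimize its area. In a fixed mesh of a convex domain this takes polynomial time, as shown by Sullivan \cite{Su} and by Dunfield and Hirani \cite{DH}. Without a mesh it is the oriented Plateau problem. Its solutions are smooth and embedded in the interior, and for a smooth knot they are genuine Seifert surfaces \cite{HS}.

Two questions arise for a polygon with $n$ edges. How complicated is the surface obtained in this way? How hard is it to compute its area? There are reasons to expect tame answers. Every such polygon has a Seifert surface with at most $7n^2$ triangles \cite{HL}. Moreover, since the topology is free and the codimension is one, the minimization is equivalent to a convex problem.

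We show that both expectations fail, already for unknots.
\begin{itemize}
\item The genus of every least-area surface can be exponential in $n$ (Theorem~\ref{thm:genus}).
\item Computing the least area within $2^{-k}$, with $k$ given in unary, is PSPACE-hard (Theorem~\ref{thm:hard}).
\end{itemize}
In particular, unless $\mathrm P=\mathrm{PSPACE}$, one cannot construct in polynomial time a mesh on which the algorithms of \cite{Su,DH} reach this accuracy.

The closest earlier results go in the opposite direction. Hass, Snoeyink and Thurston \cite{HST} found unknotted polygons whose embedded spanning discs need exponentially many triangles. Hass, Lagarias and Thurston \cite{HLT} proved an analogous lower bound for the area of such discs. Thus least genus can force exponential size; we show that least area can force exponential genus.

Curves whose minimizers have large or infinite genus appear in \cite{AT,Fl}, and in a Riemannian $\R^4$ in \cite{DDH}. We know of no earlier lower bound that is superpolynomial in the number of edges. On the computational side, least spanning area is NP-hard when the ambient $3$-manifold is part of the input \cite{AHT,DH}. That result exploits the second homology of the manifold, which is absent here.

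The idea of the proof is the following. Take a plane graph and multiply it by a vertical interval, so that every edge becomes a rectangular page. Where four pages meet, replace their common side by four very close vertical segments. At each height the pages can be attached to these segments in two ways of nearly equal cost, and their slopes decide between the two. The choice displaces the sides of the pages. Each page is almost the graph of a harmonic function, so this displacement determines, by a convolution, its slope at the next vertex. If the clusters of segments shrink rapidly along the graph, information travels in one direction only.

We obtain a circuit of convolutions and thresholds. A bounded piece of circuit can double the number of heights at which the choice changes, and these changes create handles.

We borrow several ideas. Convolution followed by thresholding is the basic step of the scheme of Merriman, Bence and Osher \cite{MBO}. Our operations on sets are those of mathematical morphology \cite{Se}. Treating the height as a parameter was suggested by Carstensen's parametric network problems with many breakpoints \cite{Ca}.

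Section~\ref{sec:prel} contains the tools from geometric measure theory and the definition of networks. In Section~\ref{sec:main} we state the results and prove the simulation theorem. Section~\ref{sec:circuits} constructs the circuits and completes the proofs.

\subsection{Surfaces, area and genus}

Let $\Gamma$ be an oriented polygonal link. We write $\Area(\Gamma)$ for the least mass $\Ms(T)$ of an integral $2$-current $T$ with $\partial T=\Gamma$. By polyhedral approximation, this is the infimum of the areas of the piecewise linear homological Seifert surfaces of $\Gamma$. A current attaining it is a \emph{minimizer}. The \emph{genus} of a minimizer $T$ is the supremum of the genera of the compact subsurfaces of the smooth surface $\spt T\setminus\Gamma$. With this definition, the behaviour of $T$ at the corners of $\Gamma$ plays no role.

\section{Preliminary notions}\label{sec:prel}

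\subsection{Minimizing currents}

Points of $\R^3$ are written $(x,z)$ with $x\in\R^2$, and $T_z$ is the horizontal slice of $T$ at height $z$. For an integer-valued function $w$ of locally bounded variation, $\partial w$ is the boundary of the $3$-current with multiplicity $w$. For a set $E$ we put $\partial E=\partial 1_E$. In a convex open set, every integral $2$-cycle has the form $\partial w$.

We use the following facts; see \cite{Fe,Gi,Si} for (F1)--(F4).

\begin{itemize}
\item[(F1)] Minimizers exist. Away from the boundary, their supports are smooth embedded minimal surfaces, so linear functions obey the maximum principle on them. Suppose that minimizing currents of bounded mass, without boundary in an open set, converge weakly. Then they converge smoothly near the points where the limit has multiplicity one.

\item[(F2)] We have $\partial w=\sum_k\partial\{w\ge k\}$, and the masses add. Every summand in a mass-additive decomposition of a minimizing current is minimizing. If $\partial E$ is minimizing in a ball and its support contains the centre, then $E$ and its complement each fill at least a fixed fraction of the ball.

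\item[(F3)] Let $\partial E$ be minimizing in a ball of radius $r$ centred on a plane $\{y=0\}$. Suppose that $\{y<-h\}\subset E\subset\{y<h\}$ there, with $h/r$ below an absolute constant. Then, in the ball of radius $r/2$, $\partial E$ is the graph of a solution $u$ of the minimal surface equation, and $|\nabla^ju|\le \mathrm{const}\cdot h/r^j$ for $j=1,2$.

\item[(F4)] If $\nu$ is the unit normal of $T$, then $\int\Ms(T_z)\,dz=\int\sqrt{1-\nu_3^2}\,d\|T\|$. Every integral $1$-current is a mass-additive sum of loops and of simple paths joining its boundary points.

\item[(F5)] (Hardt--Simon \cite{HS}.) Near a point where $\partial T$ is a straight segment of multiplicity one, a minimizer $T$ has one of two forms. Either it is an embedded $C^1$ surface with boundary, or it is carried by a smooth surface containing the segment, with multiplicities $k\ge2$ and $k-1$ on the two sides.
\end{itemize}

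We also need the usual exchange inequality. Put $w_+=\max\{w,0\}$.

\begin{lemma}\label{lem:exchange}
If $T-T'=\partial w$ in an open set, then, as measures on that set,
\[
\|T-\partial w_+\|+\|T'+\partial w_+\|\le\|T\|+\|T'\|.
\]
\end{lemma}

\begin{proof}
The four currents are carried by one rectifiable set. At almost every point of it, the jump of $w_+$ lies between $0$ and the jump of $w$. So the two new multiplicities lie between the two old ones and have the same sum. The claim follows from the convexity of the absolute value.
\end{proof}

\subsection{Networks, gates and signals}

\begin{defin}
A \emph{network} $G$ is a finite connected directed plane graph, whose edges $e$ are axis-parallel segments of lengths $\ell_e\le1$, with the following data.
\begin{itemize}
\item Every vertex $v$ is the centre of a disc $D_v$ of radius $\rho_v$. These discs have disjoint interiors, and the discs of adjacent vertices are tangent.
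\item Every vertex has a positive integer \emph{rank} $\rk(v)$, which increases by one along each directed edge.
\item Every vertex is either a \emph{gate}, of degree four, or a leaf. A leaf is a \emph{source} if its edge is outgoing, and a \emph{sink} otherwise. Each leaf carries a continuous piecewise linear function $f_v:\R\to[-1,1]$ with finitely many pieces.
\end{itemize}
An integer $M\ge2$ is a \emph{bound} for $G$ if the number of vertices, the ranks and the Lipschitz constants of the $f_v$ are at most $M$, while the radii and the distances between disjoint edges are at least $1/M$.
\end{defin}

Fix a bound $M$, and put $\mu=1/M$ and
\[
P_\ell(z)=\frac{\pi}{4\ell^2\cosh^2(\pi z/2\ell)}.
\]
This is the normal derivative of the Poisson kernel of a strip. More precisely, let $h(s,z)$ be bounded and harmonic for $0<s<\ell$, with boundary values $0$ at $s=0$ and $g$ at $s=\ell$. Then $\partial_sh(0,\cdot)=P_\ell*g$. We have
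\begin{equation}\label{eq:logistic}
(\ell P_\ell*1_{[0,\infty)})(z)=\lambda(\pi z/\ell),\qquad \lambda(t)=\frac1{1+e^{-t}}.
\end{equation}

We define lower and upper \emph{signals} $\sigma_v^-\le\sigma_v^+$ by induction on the rank. At a source, $\sigma_v^\pm=f_v$. At a gate, put
\[
a_v^\pm=\sum_{e=(v',v)}P_{\ell_e}*\sigma_{v'}^\pm,
\]
where the sum is over the incoming edges. Set $\sigma_v^-=1$ where $a_v^-\ge\mu$, and $\sigma_v^-=-1$ elsewhere. Set $\sigma_v^+=-1$ where $a_v^+\le-\mu$, and $\sigma_v^+=1$ elsewhere.

\subsection{The link of a network}\label{sec:link}

Given a small $\eta>0$, put
\[
b=\lceil\log(1/\eta)\rceil,\qquad H=(M+3)b+10,\qquad \eps_v=\eta^{20+\rk(v)}.
\]
When an edge $e$ is regarded as a current, we orient it from its end of even rank to its end of odd rank. Let $\nn_e$ be its left unit normal. Let $y$ be the signed distance from the line of $e$ in the direction $\nn_e$; the word ``below'' always refers to $y$. We orient $\R^3$ so that $e\times\R$ is oriented as the boundary of $\{y<0\}$.

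At a gate $v$ the four normals turn in the same sense. Hence the unit directions $\ee_i$ of the four edges, pointing away from $v$, can be indexed by $i\in\mathbb Z/4$ so that the $i$th normal is $\ee_{i+1}$. On the $i$th edge we use the coordinates
\[
s=\langle x-v,\ee_i\rangle,\qquad y=\langle x-v,\ee_{i+1}\rangle .
\]
With $\eps=\eps_v$, the \emph{corners} of the gate are $p_i=v+\eps(\ee_i+\ee_{i+1})$. In the $i$th coordinates, $p_i=(\eps,\eps)$ and $p_{i-1}=(\eps,-\eps)$.

The corners span the \emph{central square}. The $i$th \emph{arm} is
\[
\{s>\eps,\ |y|\le\eps+(s-\eps)/2\},
\]
and $W$ is the union of the central square and the four arms. We denote by $Q_v$ the axis-parallel square with centre $v$ and side $\rho_v$.

For an edge $e$ and $|z|\le H$, consider the segment obtained by moving the ends of $e$ as follows. An end at a gate moves to the corner with $s=\eps_v$, $y=-\eps_v$. An end at a leaf moves to $v+\eps_vf_v(z)\nn_e$. As $z$ varies, these segments, placed at height $z$, sweep out an oriented disc $S_e$. For small $\eta$ the discs are embedded and disjoint. We define
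\[
T^0=\sum_eS_e,\qquad \Gamma(G,\eta)=\partial T^0 .
\]
This is a polygonal unlink. Its number of edges is linear in the number of vertices of $G$ plus the total number of pieces of the $f_v$.

A reflection, combined with reversal of all currents, turns a gate of odd rank into one of even rank. In local arguments we therefore assume that the four edges are oriented away from the gate. Another reflection replaces $y$ by $-y$ on all four edges. We refer to it as \emph{the symmetry of the gate}.

\begin{lemma}\label{lem:planar}
Let $L$ be the sum of four segments $[p_i,q_i]$ with unit directions $\xi_i=(\ee_i+k_i\ee_{i+1})/\sqrt{1+k_i^2}$, where $|k_i|\le1/2$. Let $L'$ be an integral $1$-current with $\partial L'=\partial L$. Decompose it into loops and paths from $p_{\varpi(i)}$ to $q_i$, where $\varpi$ is a permutation. Then
\[
\Ms(L')-\Ms(L)\ge\sum_i\langle\xi_i,p_i-p_{\varpi(i)}\rangle .
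\]
The $i$th term is $0$ if $\varpi(i)=i$, is $2\eps k_i/\sqrt{1+k_i^2}$ if $\varpi(i)=i-1$, and is at least $\eps/2$ otherwise.

If $\varpi$ is the identity, then $\Ms(L')-\Ms(L)$ is at least the total length of the loops. It is also at least $|X-p_i|-\langle\xi_i,X-p_i\rangle$ for every point $X$ of the $i$th path.
\end{lemma}

\begin{proof}
The $i$th path has length at least $\langle\xi_i,q_i-p_{\varpi(i)}\rangle$, and $|q_i-p_i|=\langle\xi_i,q_i-p_i\rangle$. This gives the first inequality and the assertion about loops. The terms are computed from the coordinates of the corners. For the last assertion, bound the length of the path before $X$ by $|X-p_i|$ and its length after $X$ by $\langle\xi_i,q_i-X\rangle$.
\end{proof}

Let $L^+$ be the sum of the four upper boundary rays of the arms, and $L^-$ the sum of the four lower ones, all oriented outwards. By Lemma~\ref{lem:planar} and the symmetry of the gate, both are length-minimizing in $Q_v$. Moreover, $(L^+-L^-)\times\R=\partial(W\times\R)$.

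\section{The main results}\label{sec:main}

\subsection{The statements}

\begin{theo}\label{thm:genus}
There is $c>0$ such that, for every sufficiently large $n$, some unknotted polygon $K\subset\R^3$ with at most $n$ edges has the following property: every minimizer with boundary $K$ has genus at least $2^{cn}$.
\end{theo}

\begin{theo}\label{thm:hard}
The following problem is PSPACE-hard. Given an unknotted polygon $K\subset\R^3$ with rational vertices and an integer $k$ in unary, compute $\Area(K)$ within $2^{-k}$.

More precisely, from a quantified Boolean formula one can construct, in polynomial time, unknotted rational polygons $K_+,K_-$ and a unary integer $k$ with the following property. The difference $\Area(K_-)-\Area(K_+)$ is at least $2^{-k}$ if the formula is true, and at most $-2^{-k}$ if it is false.
\end{theo}

Both results are consequences of the following simulation theorem. Put $\chi(z)=(1-|z|)_+$.

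\begin{theo}\label{thm:sim}
There is an absolute constant $k_0$ such that the following holds for every network $G$ with bound $M$ and every $0<\eta\le M^{-k_0}$.
\begin{itemize}
\item[$(\mathrm i)$] Let $v$ be a gate. Suppose that $[-10,10]$ contains $4g$ successive disjoint intervals of length $1/M$ on which, alternately, $\sigma_v^-=1$ and $\sigma_v^+=-1$. Then every minimizer of $\Gamma(G,\eta)$ contains, away from its boundary, a compact surface of multiplicity one and genus at least $g$.

\item[$(\mathrm{ii})$] Let $v$ be a sink attached to a gate $v'$, and let $\Gamma_\pm$ be the links obtained with $f_v=\pm\chi$. If $\sigma_{v'}^-=1$ on $[-2,2]$, then
\[
\Area(\Gamma_+)\le\Area(\Gamma_-)-\tfrac12\eps_v\eps_{v'} .
\]
If $\sigma_{v'}^+=-1$ on $[-2,2]$, the same inequality holds with $\Gamma_+$ and $\Gamma_-$ interchanged.
\end{itemize}
\end{theo}

\subsection{The proof of the simulation theorem}

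Fix a minimizer $T$ of $\Gamma=\Gamma(G,\eta)$. The letter $C$ denotes positive quantities bounded by $(Mb)^c$, with $c$ an absolute constant. In particular, $H$, $1/\mu$, $1/\ell_e$ and $\log(1/\eps_v)$ are at most $C$. By taking $k_0$ large, we make each of the finitely many expressions $C\eta^{1/4}$ that occur as small as needed.

We need three lemmas. They describe, in turn, the position of $T$, its pages and its gates.

\begin{lemma}\label{lem:confine}
The support of $T$ lies within distance $\eta$ of $G\times[-H,H]$. For every gate $v$, its part over $Q_v$ lies in $W\times\R$. Moreover, in the interior of $Q_v\times[-H,H]$,
\begin{equation}\label{eq:E}
T=L^-\times\R+\partial E\qquad\text{for some set }E\subset W\times\R .
\end{equation}
In particular, $T$ has multiplicity one there.
\end{lemma}

\begin{proof}
Define $\varphi(x)=|x-v|-\rho_v$ on the discs of even rank, $\varphi(x)=\rho_v-|x-v|$ on those of odd rank, and $\varphi=0$ elsewhere. This function is $1$-Lipschitz and increases by $\ell_e$ along each oriented edge. With $\bar\ell=\sum_e\ell_e$, we get
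\[
\Ms(T_z)\ge\partial T^0_z(\varphi)\ge\bar\ell-C\eta^{20}
\]
for almost every $z\in[-H,H]$. On the other hand, $\Ms(T)\le\Ms(T^0)\le2H\bar\ell+C\eta^{20}$. By (F4) and the Cauchy--Schwarz inequality, $\int|\nu_3|\,d\|T\|\le C\eta^{10}$. The same bound holds for $T^0$.

Write $T-T^0=\partial w_0$ with $w_0$ compactly supported. By (F1), its support lies in $\{|z|\le H\}$. The variation of $w_0$ in the direction $z$ is at most $C\eta^{10}$, so $\int|w_0|\le C\eta^{10}$. If a ball of radius $r$ centred on $\spt T$ misses $\spt T^0$, then (F2) gives $r^3\le C\eta^{10}$. This proves the first assertion.

Extend $T$ to a current $\widehat T$ by attaching vertical half-infinite strips along the top and bottom sides of the discs $S_e$. Over the interior of $D_v$, write $\widehat T-L^-\times\R=\partial w$. We normalize $w$ so that, for $|z|>H$, it is the indicator of the region between $L^-\times\R$ and the strips.

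We claim that $0\le w\le1_{W\times\R}$ near $\partial Q_v\times\R$. At distance more than $\eta$ from $G\times\R$ this holds because $w$ does not depend on $z$. Hence, near $\partial Q_v\times\R$, the sets $\{w\ge2\}$ and $\{w\le-1\}$ lie in slabs of width $2\eta$ and in $\{|z|\le H\}$. Their boundaries are mass-additive summands of $T$. By (F2), applied in balls of radius $\rho_v/100$, both sets are empty there. This proves the claim.

Thus $\zeta=(w-1_{W\times\R})_+$, restricted to $Q_v\times\R$, is compactly supported in the interior and vanishes for $|z|>H$. Since $\Ms(T-\partial\zeta)\ge\Ms(T)$, Lemma~\ref{lem:exchange} shows that adding $\partial\zeta$ to $L^+\times\R$ does not increase its mass. But $L^+$ is minimizing in every slice. By (F4), $\partial\zeta$ has $\nu_3=0$ almost everywhere. So $\zeta$ is independent of $z$, and hence $\zeta=0$.

The symmetry of the gate gives $w\ge0$. Therefore $w$ is the indicator of a subset of $W\times\R$.
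\end{proof}

Let $e$ be an edge directed from $v'$ to $v$. Put $\ell=\ell_e$, $\alpha=\eps_{v'}$ and $\eps=\eps_v=\eta\alpha$. Let $s$ be the coordinate along $e$ measured from $v$, and put $t=\ell-s$. The \emph{page} $T_e$ is the part of $T$ within distance $\eta$ of $e\times\R$, where near a gate we keep only the part over the arm of $e$.

\begin{lemma}\label{lem:page}
There is an absolute constant $c_0$ for which the following assertions hold.
\begin{itemize}
\item[$(\mathrm a)$] On $\spt T_e$ we have $0\le s\le\ell$ and $|y|\le\min\{\alpha,\ \eps+2\alpha s/\ell\}$.

\item[$(\mathrm b)$] Over $\{s\ge c_0\eps,\ t\ge c_0\alpha,\ |z|\le H-1\}$, the page is a single minimal graph $y=u(s,z)$, and
\[
|\nabla^ju|\le C(\eps+\alpha s)/\min\{s,t\}^j\qquad(j=1,2).
\]

\item[$(\mathrm c)$] Put $g_e(z)=u(\ell-\eta^2,z)/\alpha$ for $|z|\le H-1$, put $g_e=0$ elsewhere, and let $\beta_e=P_\ell*g_e$. Then, on $\spt T_e$,
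\begin{equation}\label{eq:wedge}
|y-\alpha s\beta_e(z)|\le C\eps\qquad\text{if }s\le2\sqrt\eta\text{ and }|z|\le H-b .
\end{equation}

\item[$(\mathrm d)$] If $v'$ is a source, then $|g_e-f_{v'}|\le5M\eta$ for $|z|\le H-1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:confine}, the boundary of the page consists of a part in $\{0\le s\le\eps,\ |y|\le\eps\}$, a part in $\{0\le t\le\alpha,\ |y|\le\alpha\}$, and two segments joining these sets. Apply the maximum principle to linear functions.

(b) Take a ball of radius $\min\{s,t\}/2$ centred at a point of the stated rectangle in the plane $y=0$. In this ball $T_e$ is minimizing and, by (a), lies in a thin slab. Its projection to $\{y=0\}$ has multiplicity one, since its boundary contains the top side once. So $T_e=\partial w$, with $w=1$ below the slab and $w=0$ above it. By (F2), $w$ takes no other value in a smaller ball. Now apply (F3).

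(c) Consider the rectangle $\eta^2\le s\le\ell-\eta^2$, $|z|\le H-1$. On it, the minimal surface equation and (b) give $|\Delta u|\le C\alpha^3\eta^{-8}\le\alpha\eta$.

Let $h$ be the bounded harmonic function on the strip $\eta^2<s<\ell-\eta^2$ with boundary values $0$ and $g_e$. Then $|u/\alpha-h|$ is at most $C\eta$ on the two vertical sides of the rectangle, and at most $2$ on the other two. Comparison with
\[
C\eta(2-s^2)+4\,\frac{\cosh z\,\cos s}{\cosh(H-1)}
\]
gives $|u/\alpha-h|\le C\eta$ for $|z|\le H-b$. For $\eta^2\le s\le2\sqrt\eta$, Taylor's formula gives
\[
h=(s-\eta^2)\,P_{\ell-2\eta^2}*g_e+O(Cs^2)=s\beta_e+O(C\eta).
\]
This proves \eqref{eq:wedge} for $s\ge\eta^2$. For smaller $s$ it follows from (a).

(d) Write $f=f_{v'}$ and fix $z_0$. On the boundary of the page, $y/\alpha\le f(z)+Ct$. Hence $y\le\alpha F$ there, where
\[
F=f(z_0)+M\eta+\frac M\eta\big((z-z_0)^2+4t-2t^2\big).
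\]
The gradient of $\alpha F$ is small, and its Hessian is a positive multiple of $\operatorname{diag}(-4,2)$. So $\alpha F$ is a strict supersolution of the minimal surface equation, and $y-\alpha F$ has no interior maximum on the page. Evaluating at $t=\eta^2$, $z=z_0$ gives $g_e(z_0)\le f(z_0)+5M\eta$. The lower bound is proved in the same way.
\end{proof}

For a gate $v$, let $\beta_v$ be the sum of the functions $\beta_e$ over its incoming edges. The next lemma shows that the sign of $\beta_v$ decides how the pages are attached.

\begin{lemma}\label{lem:gate}
Outside a set of measure at most $\sqrt\eta/2$, every height $z$ with $|z|\le H-2b$ and $\beta_v(z)\ge\mu/2$ has the following properties.
\begin{itemize}
\item[$(\mathrm a)$] We have $g_e(z)\ge1-3\sqrt\eta$ for every outgoing edge $e$ of $v$.
\item[$(\mathrm b)$] For every $i$, a simple path in $\spt T$ at height $z$ joins $p_i$ to the point of the $i$th page with $s=\sqrt\eta$. This path stays in the square $Q=\{|x-v|_\infty\le\sqrt\eta\}$ and avoids the other corners.
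\end{itemize}
The same holds for $\beta_v(z)\le-\mu/2$, with $-g_e$ and $p_{i-1}$ in place of $g_e$ and $p_i$.
\end{lemma}

\begin{proof}
By the symmetry of the gate, it suffices to treat the positive case. Put $\eps=\eps_v$ and $\alpha=\eps/\eta$, and measure $s$ from $v$ on all four edges. Let $\beta_i=\beta_e$ if the $i$th edge $e$ is incoming, and $\beta_i=0$ if it is outgoing. By Lemma~\ref{lem:page}(a) and (c), estimate \eqref{eq:wedge} holds with $\beta_i$ on all four pages. Also $|\beta_i|,|\beta_i'|\le C$.

Cover the heights in question by at most $C\eta^{-1/4}$ intervals $I$ of half-length $\eta^{1/4}$, each centred at such a height $z_0$. Fix one of them, and let $2I$ and $3I$ be its concentric enlargements. On $3I$, each $\beta_i$ differs from $\beta_i(z_0)$ by at most $\mu/100$. Put
\[
k_i=\alpha\big(\beta_i(z_0)-\mu/16\big),\qquad\text{so that}\qquad\sum_ik_i\ge\alpha\mu/4 .
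\]
Let $L$ be the sum of the segments $y=\eps+k_i(s-\eps)$, $\eps\le s\le\sqrt\eta$. A permutation with $\varpi(i)\in\{i,i-1\}$ for all $i$ is either the identity or the cyclic shift. Lemma~\ref{lem:planar} therefore shows that $L$ is minimizing, and that
\begin{equation}\label{eq:gap}
\Ms(L')-\Ms(L)\ge\alpha\eps\mu/4\qquad\text{whenever $\varpi$ is not the identity.}
\end{equation}

\emph{A comparison surface.} Let $E_L$ be the vertical cylinder over the union of the central square and the parts of the arms below $L$. With $E$ as in \eqref{eq:E},
\[
T-L\times\R=\partial(1_E-1_{E_L}).
\]
Over the $i$th arm, $E$ contains the region $y<\alpha s\beta_i(z)-C\eps$. Indeed, this region misses $\spt T$ and is adjacent to $L^-\times\R$. Moreover, $\alpha\beta_i(z)-k_i\ge\alpha\mu/20$ on $3I$. Consequently, over the arms and for $z\in3I$, the set $E_L\setminus E$ lies in $\{s\le\sqrt\eta/2\}$ and at most $C_1\eps$ below $L$, for some $C_1\le C$.

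Let $d(z)$ be the distance from $z$ to $\R\setminus2I$, and put
\[
\psi(s,z)=\min\{1,\ 2-2s/\sqrt\eta\}\,\big(1-d(z)/s\big)_+ .
\]
Let $Z$ be the sum of five indicator functions. Four of them are those of the sets
\[
\{\eps<s<\sqrt\eta,\quad 0<\eps+k_i(s-\eps)-y<C_1\eps\psi(s,z)\},
\]
one for each edge. The fifth is that of the product of the central square with $\R\setminus2I$. Define
\[
T'=L\times\R-\partial Z,\qquad w=1_{E_L}-1_E-Z .
\]
Then $T'-T=\partial w$. By the preceding paragraph, within $Q\times3I$ the function $w_+$ vanishes near $\partial Q\times3I$ and for $z\notin2I$. Note also that $Z=0$ for $z\in I$.

In $Q\times2I$, the current $T'$ consists of the four graphs $y=\eps+k_i(s-\eps)-C_1\eps\psi$, together with flaps at $s=\eps$ and two horizontal squares. The flaps and squares have total area at most $C\eps^2$.

Expand the area of each graph about its linear part. The first-order term integrates to a boundary term at $s=\eps$, of size at most $C\eps^2$. The second-order term is at most $C\eps^2\int|\nabla\psi|^2$. Since $|\nabla\psi|\le4/s$, and $\psi$ vanishes where $d(z)>s$, this integral is $O(\log(1/\eps))$. Hence
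\[
\|T'\|(Q\times2I)\le|2I|\,\Ms(L)+C\eps^2 .
\]

\emph{Good heights.} By Lemma~\ref{lem:exchange} and the minimality of $T$, the current $T''=T'-\partial w_+$ satisfies the same bound. Its slices have the same boundary as $L$, so their masses are at least $\Ms(L)$. By (F4),
\begin{equation}\label{eq:good}
\Ms(T''_z)-\Ms(L)<\alpha\eps\mu/4
\end{equation}
for all $z\in I$ outside a set of measure $C\eta$. Over all the intervals $I$, the exceptional measure is at most $C\eta^{3/4}\le\sqrt\eta/2$.

Fix a height $z\in I$ satisfying \eqref{eq:good}. By \eqref{eq:gap}, the permutation of $T''_z$ is the identity. Over $I$ we have $T''=L^-\times\R+\partial(E\cap E_L)$.

(a) For $s\ge c_0\eps$, the $i$th path of $T''_z$ is the graph of the minimum of the $i$th page and the $i$th segment. Suppose that at $s=\eta^2$ it lies at depth $\Delta$ below the segment. The last assertion of Lemma~\ref{lem:planar} gives $\Delta^2/(3\eta^2)\le\alpha\eps$, so $\Delta\le2\sqrt\eta\,\eps$. At this value of $s$ the segment has $y\ge\eps(1-C\eta)$. For an outgoing edge, this is the required bound on $g_e(z)$.

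(b) Let $U_i$ be the union of the disc of radius $\eps/4$ about $p_i$ and the part of the $i$th arm where $s\ge2\eps$ or $y\ge\eps/2$. The four sets $U_i$ are at mutual distance at least $\eps/2$. On $N=W\setminus\bigcup_iU_i$, the slices $T_z$ and $T''_z$ coincide.

For $X\in N$, the vector $X-p_i$ has length at least $\eps/4$ and makes an angle at least $\arctan(1/2)$ with $\ee_i$. By Lemma~\ref{lem:planar} and \eqref{eq:good}, the four paths of $T''_z$ avoid $N$, and its loops have total length less than $\alpha\eps$. So $T_z$ has mass less than $\alpha\eps$ in $N$.

Now decompose the restriction of $T_z$ to $Q$ as in (F4). None of its paths can pass from one set $U_i$ to another, and (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Put $H_r=H-(r+1)b$. We show by induction on $r$ that, for every edge $e$ leaving a vertex $v$ of rank $r$,
\begin{equation}\label{eq:induction}
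\int_{-H_r}^{H_r}\big((\sigma_v^--g_e)_++(g_e-\sigma_v^+)_+\big)\,dz\le10H\sqrt\eta .
\end{equation}
For a source this follows from Lemma~\ref{lem:page}(d).

Let $v$ be a gate. The kernel $P_\ell$ is bounded by $C$, and its integral outside $[-b,b]$ is at most $C\eta$. The induction hypothesis for the incoming edges therefore gives
\begin{equation}\label{eq:drive}
a_v^--\mu/2\le\beta_v\le a_v^++\mu/2\qquad\text{on }[-H_r,H_r].
\end{equation}
So Lemma~\ref{lem:gate} applies wherever $\sigma_v^-=1$ or $\sigma_v^+=-1$. Since $|g_e|\le1$ everywhere, \eqref{eq:induction} follows. Observe that the error does not grow with the rank.

\smallskip
(i) Divide the intervals into $g$ successive groups of four. In each group, use \eqref{eq:drive} to choose heights $z_1<z_2<z_3<z_4$ at which the conclusion of Lemma~\ref{lem:gate} holds. Then the first page is joined to $p_1$ at heights $z_1,z_3$, and to $p_0$ at heights $z_2,z_4$.

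Form a loop in $\spt T$ from the segment $\{p_1\}\times[z_1,z_3]$, the paths at heights $z_1,z_3$ followed up to $s=\sqrt\eta/2$, and the curve $s=\sqrt\eta/2$ on the first page. Form a second loop in the same way from $p_0$, the heights $z_2,z_4$, and the curve $s=\sqrt\eta$. The two loops meet exactly once, transversally, at $s=\sqrt\eta/2$ and $z=z_2$. Loops from different groups are disjoint.

By Lemma~\ref{lem:confine}, the multiplicity of $T$ is one near these loops. By (F5), $\spt T$ is a surface with boundary along the vertical segments, so the loops can be pushed slightly into the interior. The intersection form of a compact neighbourhood of the resulting loops has rank at least $2g$. Its genus is therefore at least $g$.

\smallskip
(ii) We treat the first case, since the second differs only in signs. Let $T$ be a minimizer of $\Gamma_-$, and use the notation of Lemma~\ref{lem:page} for $e=(v',v)$. By \eqref{eq:induction} and \eqref{eq:logistic}, $\beta_e\ge1/2$ on $[-1,1]$.

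Let $\omega(s)$ equal $1$ for $s\le\sqrt\eta$, equal $0$ for $s\ge2\sqrt\eta$, and be linear in between. Put $F=\chi(z)\omega(s)$, and deform the page $T_e$ by $y\mapsto y+2\eps F$. The resulting current has boundary $\Gamma_+$. Its mass exceeds that of $T$ by at most
\[
2\eps\int\langle\nabla^Ty,\nabla^TF\rangle\,d\|T_e\|+C\eps^2\int|\nabla F|^2\,d\|T_e\|,
\]
where $\nabla^T$ is the tangential gradient. The second term is at most $C\eps^2/\sqrt\eta=C\alpha\eps\sqrt\eta$.

To estimate the first term, choose $z_*\in(1,2)$ so that the slices at $\pm z_*$ have mass at most $C$. The part of $T_e$ in $\{s<c_0\eps,\ |z|<z_*\}$ has a boundary of mass at most $C$, lying within $C\eps$ of a vertical line. Homotopy to that line fills this boundary with area at most $C\eps$. By minimality, this part has mass at most $C\eps$, and it contributes at most $C\eps$ to the integral.

On the remaining part the integral is
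\[
\iint\frac{u_sF_s+u_zF_z}{\sqrt{1+|\nabla u|^2}}\,ds\,dz .
\]
By Lemma~\ref{lem:page}(b), the contribution of $u_zF_z$ is at most $C(\eps+\alpha\sqrt\eta)$. Where $F_s\ne0$ we have $|\nabla u|\le C\alpha$. Thus, by \eqref{eq:wedge}, the contribution of $u_sF_s$ is at most
\[
-\frac1{\sqrt\eta}\int\chi(z)\big(u(2\sqrt\eta,z)-u(\sqrt\eta,z)\big)\,dz+C\alpha^3\le-\frac\alpha2+C\alpha\sqrt\eta .
\]
Altogether, the mass changes by at most $-\alpha\eps+C\alpha\eps\sqrt\eta\le-\alpha\eps/2$.
\end{proof}

\section{The circuits}\label{sec:circuits}

\subsection{Interval circuits and thresholds}

Let $X\subset\R$ be a finite union of disjoint compact intervals. For $r\ge0$, its \emph{dilation} $X^r$ is $X+[-r,r]$. Its \emph{erosion} $X^{-r}$ is the set of points $z$ with $[z-r,z+r]\subset X$.

An \emph{interval circuit} is an acyclic plane directed graph of maximum degree three whose nodes $v$ carry such sets $X_v$. The sets at the input nodes are prescribed. Every other node computes either the union or the intersection of two inputs, or $X^{r_v}$ from one input $X$, where $r_v\in\R$. We put $r_v=0$ at nodes with two inputs. A node with one input and $r_v=0$ is a \emph{relay}.

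A node has \emph{resolution} $\tau$ if the endpoints of its input sets, listed together, are at mutual distance at least $\tau$. If $r_v>0$, we also require that the length of every gap of the input differ from $2r_v$ by at least $\tau$. If $r_v<0$, we require that the length of every component differ from $2|r_v|$ by at least $\tau$.

A network \emph{carries} an interval circuit if the following conditions hold. Its gates are the non-input nodes, the input nodes are sources, and the edges of the circuit are edges of the network. The circuit edges entering a gate $v$ have a common length $\ell_v$. Every gate has a further source, called its \emph{threshold}, at distance at most $\ell_v$. All remaining sources carry the function $0$.

\begin{lemma}\label{lem:threshold}
Let $G$ carry an interval circuit, and put
\[
\delta=\frac{\min_v\ell_v}{10\max_v\rk(v)} .
\]
Suppose that every gate has resolution $\tau_v\ge\ell_v\log(100/\delta)$. Then one can choose constant functions at the thresholds, and $(1/\delta)$-Lipschitz functions at the inputs, with the following property. For every bound
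\[
M\ge\frac4\delta\,\max_v e^{\pi|r_v|/\ell_v},
\]
we have $\sigma_v^-=\sigma_v^+=2\cdot1_{X_v}-1$ at all points at distance at least $\rk(v)\delta$ from $\partial X_v$. This remains true if the thresholds are changed by at most $1/(3M^2)$.
\end{lemma}

\begin{proof}
At an input, interpolate $2\cdot1_{X_v}-1$ linearly within distance $\delta$ of each endpoint.

At a gate, write $\ell,r,\tau$ for its parameters and put $\kappa=\pi/\ell$. Let $\theta$ be $\lambda(-\kappa r)$ for a node with one input, $1/2$ for a union, and $3/2$ for an intersection. Choose the constant at the threshold so that
\[
a_v^\pm=\frac2\ell\Big(\sum_{v'}\ell P_\ell*\frac{1+\sigma_{v'}^\pm}2-\theta\Big),
\]
where $v'$ runs over the inputs of $v$ in the circuit. This constant lies in $[-1,1]$.

By induction, the inputs are correct at distance at least $\gamma=(\rk(v)-1)\delta$ from their endpoints. We have $\kappa(\delta+2\gamma)\le1$ and $\gamma+\delta<\tau/2$. Passing to complements interchanges upper and lower signals, $r$ and $-r$, and unions and intersections. So it suffices to bound $a_v^-(z)$ from below when $z$ lies at depth at least $\gamma+\delta$ in $X_v$, provided that we allow unbounded intervals.

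Suppose first that there is one input. By the resolution hypothesis, it has a component $[x,x']$ such that
\[
\min\{x'-x,\ x'-x+2r\}\ge\tau,\qquad x-r+\gamma+\delta\le z\le x'+r-\gamma-\delta .
\]
The function $\ell P_\ell*1_{[x+\gamma,x'-\gamma]}$ is symmetric and unimodal. By \eqref{eq:logistic}, its value at $z$ is at least
\[
\lambda\big(\kappa(\delta-r)\big)-\lambda\big(\kappa(\delta+2\gamma-r-(x'-x))\big)
\ge\theta+e^{-\kappa|r|}\Big(\frac{\kappa\delta}{11}-3e^{-\kappa\tau}\Big).
\]
Here we used $\lambda'(t)\ge e^{-|t|}/4$, $\lambda(t)\le e^t$ and $r+x'-x\ge|r|+\tau$. Unbounded intervals are limiting cases.

Suppose now that there are two inputs. At most one of their endpoints is at distance less than $\tau/2$ from $z$. An input containing $z$ at depth $\gamma+\delta$ contributes at least $\frac12+\kappa\delta/11-3e^{-\kappa\tau/2}$ to the sum. An input containing $z$ at depth $\tau/2$ contributes at least $1-6e^{-\kappa\tau/2}$. For a union, some input is of the first kind. For an intersection, one input is of the first kind and the other is of the second.

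Since $\kappa\ge\pi$ and $e^{-\kappa\tau/2}\le\delta/100$, in every case
\[
a_v^-(z)\ge\tfrac13\delta e^{-\kappa|r|}\ge\tfrac43\mu .
\]
The permitted change of the threshold alters $a_v^\pm$ by at most $\mu/3$.
\end{proof}

\subsection{A pattern that reproduces itself}

Put $B=[-4,0]\cup[7,8]$. Erosion removes the short component of $B$, whereas dilation merges the two components. For $0\le x<x'\le1$ we obtain
\[
(B^{-1})^{1+x'}=[-4-x',x'],\qquad (B^4)^{-(8+x)}=[x,4-x].
\]
The intersection of these two sets is $[x,x']$.

Let $V\subset[0,1]$ be a finite union of disjoint intervals. Copy $B$ along a binary tree of relays, produce each component of $V$ as above, and collect the components along a binary tree of unions. This is a series-parallel circuit, hence a plane one, and it turns $B$ into $V$. We call it the \emph{generator} of $V$. All its sets lie in $[-8,12]$, and all its parameters satisfy $-9\le r_v\le4$. Its nodes have resolution at least the least distance between two endpoints of $V$.

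Put $q=1/100$. For a binary word $\mathbf x=x_1\cdots x_j$, define
\[
z_{\mathbf x}=\sum_{i=1}^jq^{i-1}\,\frac{1+2x_i}4,\qquad B_j=\bigcup_{|\mathbf x|=j}(z_{\mathbf x}+q^jB).
\]
The points $z_{\mathbf x}$ with $|\mathbf x|=j$ are at mutual distance at least $49q^j$. So the generator of $V$, with its parameters multiplied by $q^j$, acts separately on the $2^j$ copies of $B$ in $B_j$. Its output is
\begin{equation}\label{eq:copies}
\bigcup_{|\mathbf x|=j}(z_{\mathbf x}+q^jV),
\end{equation}
and its resolution is multiplied by $q^j$.

In particular, for $V=(\frac14+qB)\cup(\frac34+qB)$ it turns $B_j$ into $B_{j+1}$. We call this circuit the $j$th \emph{splitter}. Its size does not depend on $j$.

\subsection{Quantified formulas}\label{sec:qbf}

Consider a formula $\mathsf Q_1x_1\cdots\mathsf Q_mx_m\,\Phi$, where $\Phi$ is a binary tree of conjunctions and disjunctions with $N$ literals as leaves. Deciding its truth is PSPACE-complete \cite{SM}. We represent an assignment $\mathbf x\in\{0,1\}^m$ by the interval $J_{\mathbf x}=z_{\mathbf x}+q^m[0,1]$.

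Suppose that the $k$th leaf is a literal of $x_i$. Starting from its own input $B$, we produce $B_{i-1}$ by a chain of splitters. We then apply the generator of
\[
V=\Big[\frac k{10N},\ \frac12-\frac k{10N}\Big]
\]
if the literal is negative, and the generator of $V+\frac12$ if it is positive. The resulting set \eqref{eq:copies} contains $J_{\mathbf x}$ if the literal is true at $\mathbf x$, and is disjoint from $J_{\mathbf x}$ otherwise. One more chain produces $B_m$, and from it $\bigcup_{\mathbf x}J_{\mathbf x}$.

The endpoints of these $N+1$ sets are at mutual distance at least $q^m/(10N)$. Indeed, within a copy of $[0,1]$ at a given level, the endpoints of that level are distinct multiples of $1/(10N)$ in $[0,0.1]\cup[0.4,0.6]\cup[0.9,1]$. Those of deeper levels lie in $[0.25,0.26]\cup[0.75,0.76]$.

Evaluate $\Phi$ by unions and intersections, and intersect the result with $\bigcup_{\mathbf x}J_{\mathbf x}$. We obtain the union $F_m$ of the intervals of the satisfying assignments.

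Call a word $\mathbf x$ of length $j$ \emph{true} if $\mathsf Q_{j+1}x_{j+1}\cdots\mathsf Q_mx_m\,\Phi$ holds at $\mathbf x$. For $j=m-1,\dots,0$, define
\[
F_j=
\begin{cases}
(F_{j+1})^{q^j}&\text{if }\mathsf Q_{j+1}=\exists,\\[2pt]
\big((F_{j+1})^{q^j}\big)^{-1.1\,q^j}&\text{if }\mathsf Q_{j+1}=\forall .
\end{cases}
\]
We claim that $F_j$ consists of one interval for each true word $\mathbf x$ of length $j$. This interval lies in $z_{\mathbf x}+q^j[-2,2]$ and has length at least $q^j/5$.

The claim holds for $j=m$. For the inductive step, use coordinates with origin $z_{\mathbf x}$ and unit $q^j$. The intervals of the two children of $\mathbf x$, when present, lie in $[0.23,0.27]$ and $[0.73,0.77]$. After dilation by $1$, a single child gives an interval of length between $2$ and $2.04$. Two children give one interval of length at least $2.46$. Erosion by $1.1$ removes the former and leaves length at least $0.26$ of the latter. This proves the claim, and shows that these nodes have resolution $q^{j+1}/5$.

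The last node of the circuit dilates $F_0$ by $5$. Its set contains $[-3,3]$ if the formula is true, and is empty otherwise.

\subsection{The layout}

\begin{lemma}\label{lem:layout}
After insertion of relays, the following circuits are carried by networks satisfying the hypothesis of Lemma~\ref{lem:threshold}.
\begin{itemize}
\item[$(\mathrm a)$] The chain of $m$ splitters that turns $B$ into $B_m$. The network has $O(m)$ vertices.
\item[$(\mathrm b)$] The circuit of Section~\ref{sec:qbf}, with a sink attached to its last node. The network has rational data and is constructed in polynomial time, and $M$ can be chosen with polynomially many digits.
\end{itemize}
\end{lemma}

\begin{proof}
We begin with (b). Divide the circuit into stages $0,\dots,m$, placed from left to right. They are crossed by $N+2$ horizontal lanes: one for each of the $N+1$ chains, in the order of the leaves, and a topmost return lane.

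In stage $j<m$, the lane of a chain contains its splitter or generator of scale $q^j$, or a plain wire if the chain has already ended. The return lane, directed to the left, computes $F_j$ from $F_{j+1}$. Stage $m$ contains the last generator and the tree of $\Phi$, whose output enters the return lane. The last node lies in stage $0$.

Draw each stage orthogonally on an integer grid, in a vertical strip whose sides have half-integer abscissae. Let the $k$th lane cross the left side at height $100Dk$ and, for $j<m$, the right side at height $Dk$, where $D$ is a large constant. This can be done in polynomial size: draw the bounded circuits on the lanes, and then lower the lanes one at a time, starting with the lowest. The tree in stage $m$ is drawn with its leaves in their natural order. We let the drawing use only grid lines whose coordinates are multiples of $4$, and keep the nodes away from the sides.

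Put a relay at every grid point of a wire, and a disc of diameter $1$ at every node and relay. Scale stage $j$ by $q^j$ and place the strips side by side. The lanes then match, and the discs on the two sides of a crossing are tangent.

To define ranks, number the original nodes in topological order. Give the $i$th node the rank $iD'$, where $D'$ exceeds the number of edges of every wire. On each wire, replace the disc of the first relay by a row of equal smaller discs, as many as are needed for the rank to increase by one at each step.

Finally, attach a leaf in every unused direction of every gate, with radius one tenth of the smallest radius so far. There is room for these discs, because the adjacent grid cell in an unused direction is empty. Since the circuit has degree at most three, every gate receives a threshold. One further leaf of the last node is the sink.

The number of vertices and the ranks are polynomial. A gate of stage $j$ has $\ell_v\le100q^j$ and resolution $q^{j+1}/(10N)$. At the original nodes, $\ell_v=q^j$ and $|r_v|\le9q^j$. Now shrink the plane by a factor $\Lambda\ge100$, without changing the circuit. Then
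\[
\frac{\tau_v}{\ell_v}\ge\frac{\Lambda}{10^5N},\qquad
\frac{|r_v|}{\ell_v}\le9\Lambda,\qquad
\log\frac1\delta=O(m+\log N+\log\Lambda).
\]
So a polynomial value of $\Lambda$ satisfies the hypothesis of Lemma~\ref{lem:threshold}, and $\log M$ can be taken polynomial. The thresholds need only polynomially many digits, and are computed in polynomial time.

For (a), use a single lane. All the stages are then scaled copies of one drawing. Adjust the ranks once in that drawing, and repeat the adjustment in every copy. Each stage has a bounded number of vertices, and shrinking the plane does not change this number.
\end{proof}

\subsection{The proofs of Theorems~\ref{thm:genus} and~\ref{thm:hard}}

We first turn the link $\Gamma(G,\eta)$ into an unknot. Two discs $S_e$ that are consecutive at a gate can be joined by a narrow band. We attach it to their top sides and let it arch in $\{z\ge H\}$ over the quadrant between them. Each band has a bounded number of edges and can be made compatible with the orientations.

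Since $G$ is connected, we can choose disjoint bands that join all the discs in the pattern of a tree. The union is an embedded disc, so its boundary $K$ is an unknotted polygon. Moreover, $|\Area(K)-\Area(\Gamma(G,\eta))|$ is at most the total area of the bands.

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Take the network of Lemma~\ref{lem:layout}(a), with the functions of Lemma~\ref{lem:threshold}. Its last gate carries $B_m\subset[0,1]$, which has $2^{m+1}$ components. All components and gaps have length at least $q^m$, while $\rk(v)\delta\le q^m/10$. For large $M$, Theorem~\ref{thm:sim}(i) therefore applies with $g=2^m$. Fix such an $M$, fix $\eta\le M^{-k_0}$, and let $\Gamma=\Gamma(G,\eta)$.

The unknot $K$ obtained from $\Gamma$ has $O(m)$ edges. We claim that, if the bands are narrow enough, all its minimizers have genus at least $2^m$.

Otherwise there are minimizers $T_j$ of smaller genus, for band widths tending to zero. A subsequence converges to a current $T$ with boundary $\Gamma$ and mass at most $\Area(\Gamma)$, that is, to a minimizer. By the proof of Theorem~\ref{thm:sim}(i), $T$ contains a compact surface of multiplicity one and genus at least $2^m$ in $\{|z|<H\}\setminus\Gamma$. The currents $T_j$ have no boundary in this open set. By (F1), for large $j$ they contain a diffeomorphic copy of that surface, which is a contradiction.
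\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take the network of Lemma~\ref{lem:layout}(b), with sink $v$ and last gate $v'$. By Lemma~\ref{lem:threshold}, on $[-2,2]$ we have $\sigma_{v'}^-=1$ if the formula is true, and $\sigma_{v'}^+=-1$ if it is false.

Put $\eta=M^{-k_0}$, with $k_0$ an integer. The ranks and $\log M$ are polynomial, so the vertices of $\Gamma_\pm$ are rational with polynomially many digits. Add rational bands of total area at most $\eps_v\eps_{v'}/10$ to obtain unknots $K_\pm$.

By Theorem~\ref{thm:sim}(ii), the difference $\Area(K_-)-\Area(K_+)$ has the required sign and absolute value at least $\frac3{10}\eps_v\eps_{v'}$. This is at least $2^{-k}$ for a polynomially bounded $k$. Computing the two areas within $2^{-k-2}$ therefore decides the formula.
\end{proof}

\end{document}
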